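\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\DP}{{\mathrm P}}
\newcommand{\DE}{{\mathrm E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\hat\beta}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
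\title[Moments of order $\log N$]{Moments of order $\log N$ for 2D Gaussian polymers in the weak disorder regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_N$ be the partition function of the two-dimensional Gaussian directed polymer at inverse temperature $\beta_N\sim\hb\sqrt{\pi/\log N}$, with $\hb\in(0,1)$. We determine the growth of $\IE[W_N^q]$ for $q\sim\alpha\log N$, for all $\alpha>0$ except at most two critical values. Below a threshold $\alpha_c$, the ratio $\log\IE[W_N^q]/(\log N)^2$ converges to an integral of Gross--Pitaevskii energies. Above $\alpha_c$, $\log \IE[W_N^q]$ grows like an explicit power of $N$. It follows that the log-normal asymptotics $\log\IE[W_N^q]\sim\binom q2\log\frac1{1-\hb^2}$ hold if and only if $q=o(\log N)$. The upper bounds come from explicit supersolutions and use no chaos expansion.
\end{abstract}
\maketitle

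\section{Introduction and statement of results}
Let $(S_n)$ be simple random walk on $\Z^2$, with expectation $\DE$, and let $\omega(n,x)$ be independent standard Gaussian variables, with expectation $\IE$. Fix $\hb\in(0,1)$ and put
\[
W_N=\DE_0\Big[e^{\sum_{n=1}^N\beta_N\omega(n,S_n)-N\beta_N^2/2}\Big],\qquad \beta_N^2=\frac{\hb^2}{R_N},
\]
where $R_N=\sum_{n=1}^N\DP_0(S_{2n}=0)=\pi^{-1}\log N+O(1)$. Caravenna, Sun and Zygouras \cite{CSZ} proved that $\log W_N$ is asymptotically Gaussian, with variance $\lambda^2=-\log(1-\hb^2)$ and mean $-\lambda^2/2$. This suggests that
\begin{equation}\label{eq:lognormal}
\log\IE[W_N^q]=(1+o(1))\,\lambda^2\binom q2
\end{equation}
for integers $q=q(N)\ge2$ that do not grow too fast.

For fixed $q$, \eqref{eq:lognormal} is proved in \cite{LZ,CZ1}. Cosco and Zeitouni \cite{CZ1} obtained the upper bound when $\hb$ is small and $\limsup\binom q2/\log N<(1-\hb^2)/(3\hb^2)$. Cosco and Nakajima \cite{CN} removed the factor $3$ and the restriction on $\hb$. The lower bound for $q=O(\sqrt{\log N})$ is in \cite{CZ2}, which also shows that the moments grow exponentially in $N$ once $q$ exceeds a large multiple of $\log N$. Liu and Xie \cite[Theorems 1.1 and 1.2]{LX} deduced from Gaussian convexity that
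\begin{equation}\label{eq:LX}
q\mapsto\frac{\log\IE[W_N^q]}{q(q-1)}\quad\text{is nondecreasing on }(1,\infty),
\end{equation}
which gives the lower bound for all $q$. Liu \cite{Liu} found that the collision times of $q$ walks stop being asymptotically independent at $q\asymp(\log N)^{1/3}$, because of a correction of order $q^3/\log N$.

We treat here the scale $q\asymp\log N$, on which \eqref{eq:lognormal} breaks down. The answer involves three variational problems. The first two are over $\varphi\in H^1(\R^2)$ with $\|\varphi\|_2=1$:
\begin{equation}\label{eq:E}
\cE(a)=\sup_\varphi\int\Big(2a\varphi^4-\frac{|\nabla\varphi|^2}2-\Big(\frac{|y|^2}8-\frac12\Big)\varphi^2\Big)dy,
\qquad
\kappa_*=\inf_\varphi\frac{\int|\nabla\varphi|^2}{4\int\varphi^4}.
\end{equation}
The number $8\kappa_*\approx11.70$ is the critical mass of the Gagliardo--Nirenberg inequality \cite{W}. The function $\cE$ is convex, $\cE(0)=0$, and $\cE\le1/2$ on $[0,\kappa_*]$.

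The third problem is on the lattice. Let $X$ be a random even site of $\Z^2$ taking finitely many values, and let $Y$ be a random neighbour of $X$. Write $\mu,\nu$ for their laws and $H$ for Shannon entropy. Taking the infimum over all joint laws, set
\begin{equation}\label{eq:kappa0}
\kappa_0=\inf\frac{2\,d(X,Y)}{\|\mu\|_2^2+\|\nu\|_2^2},\qquad d(X,Y)=2\log4-H(Y|X)-H(X|Y).
\end{equation}
Appendix \ref{app} shows that
\begin{equation}\label{eq:kappas}
1/2\le\kappa_0\le\kappa_*\le\pi/2 .
\end{equation}
Finally, for $\alpha>0$ and $s\in[0,1]$, let
\[
a(s)=\frac{\pi\hb^2\alpha}{1-\hb^2s},\qquad
\alpha_c=\frac{\min\{\kappa_0,(1-\hb^2)\kappa_*\}}{\pi\hb^2},\qquad
\alpha_0=\frac{\kappa_0}{\pi\hb^2}.
\]

\begin{theorem}\label{th:main}
Let $\hb\in(0,1)$ and suppose that $q/\log N\to\alpha\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $\alpha<\alpha_c$, then
\[
\lim_{N\to\infty}\frac{\log\IE[W_N^q]}{(\log N)^2}=\Lambda(\alpha):=\alpha\int_0^1\cE(a(s))\,ds .
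\]
\item[(ii)] If $\alpha_c<\alpha<\alpha_0$, then
\[
\lim_{N\to\infty}\frac{\log\log\IE[W_N^q]}{\log N}=1-\frac1{\hb^2}+\frac{\pi\alpha}{\kappa_*}\in(0,1).
\]
\item[(iii)] If $\alpha>\alpha_0$, then $\log\IE[W_N^q]\asymp N\log N$.
\end{enumerate}
\end{theorem}

By \eqref{eq:kappas}, the range in (ii) is nonempty at least when $\hb^2>1-1/\pi$. For smaller $q$ the method gives a uniform estimate.

\begin{theorem}\label{th:small}
For each $\hb\in(0,1)$ there are $c,C>0$ such that, for large $N$ and all integers $2\le q\le c\log N$,
\[
-\frac{Cq^2}{\log N}\le\log\IE[W_N^q]-\lambda^2\binom q2\le\frac{Cq^3}{\log N}.
\]
\end{theorem}

The order of this correction is the one identified in \cite{Liu}, and the lower bound is essentially \eqref{eq:LX}. We include Theorem \ref{th:small} because it covers the whole range below Theorem \ref{th:main}.

\begin{corollary}\label{cor}
Let $\hb\in(0,1)$.
\begin{enumerate}
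\item[(a)] The asymptotics \eqref{eq:lognormal} hold if and only if $q=o(\log N)$.
\item[(b)] If $1\ll x_N\ll\log N$, then $\log\IP(\log W_N\ge x_N)\sim-x_N^2/(2\lambda^2)$.
\item[(c)] If $0<\alpha<\alpha_c$ and $x=\Lambda'(\alpha)$, then
\[
\log\IP(\log W_N\ge x\log N)\sim-(\alpha x-\Lambda(\alpha))(\log N)^2 .
\]
\end{enumerate}
\end{corollary}

Part (b) was proved in \cite{CN} for $x_N$ up to a certain multiple of $\sqrt{\log N}$.

\begin{remark}
Frank and Seiringer \cite{FS}, confirming predictions of Rajeev and of Hammer and Son, proved that the ground state energies $\mathfrak e_q$ of $q$ planar bosons with point interactions satisfy $q^{-1}\log(\mathfrak e_q/\mathfrak e_2)\to\pi/\kappa_*$. Inserting $|\mathfrak e_2|\approx N^{-1/\hb^2}$ into $N|\mathfrak e_q|$ formally gives the exponent in (ii). In their model the range of the interaction is sent to zero before $q\to\infty$, whereas here the two limits are taken together. Junge and Visconti \cite{JV} treat attractive potentials of range $e^{-q^\gamma}$ with $\gamma<1$. Our setting corresponds to $\gamma=1$, where the coupling $a(0)$ is renormalized to $a(s)$ at time $N^s$. Neither result is used below.
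\end{remark}

\begin{remark}
Several devices in the proof come from many-body quantum mechanics. Trading a singular pair potential for a soft one goes back to Dyson; see \cite{LY} for the planar case. The cancellation in the three-body term, and its control by a Hardy inequality in $\R^4$, are from \cite{HHLT}; see also \cite{LR}. The partition of unity in Section \ref{sec:upper} is an IMS localization, and \cite{FS} uses one in a similar way for the kinetic energy. The conditioning in Lemma \ref{lem:lattice} is the usual one in entropic proofs of de Finetti theorems. In the lower bound, conditioning on the endpoints of time windows follows \cite{CZ2}.
\end{remark}

Section \ref{sec:2} states the main technical estimate, Theorem \ref{th:step}, and derives from it Theorem \ref{th:small} and the upper bounds in Theorem \ref{th:main}. Theorem \ref{th:step} is proved in Section \ref{sec:step}. Section \ref{sec:lower} contains the lower bounds and the proof of Corollary \ref{cor}. Section \ref{sec:disc} lists what remains open.

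\section{Intersection representation, a one-step estimate, and the upper bounds}\label{sec:2}
Write $L=\log N$, $\beta=\beta_N$ and $\br z=(1+|z|^2)^{1/2}$. For a density $k$ on $\R^2$, put $k_r=r^{-2}k(\cdot/r)$. Fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Throughout, $N$ is large.

We change coordinates so that the steps of the walk are uniform on $\{\pm1\}^2$. Then $q$ independent walks form a Markov chain $X_n$ on
\[
\cX=\{x\in(\Z^2)^q:\ x_i-x_j\in2\Z^2\text{ for all }i,j\}.
\]
Its step $\xi$ is uniform on $\{\pm1\}^{2q}$. We denote its kernel by $P$, and write $x\sim y$ if $P(x,y)>0$. Integrating out the environment gives
\begin{equation}\label{eq:moment}
\IE[W_N^q]=\DE_0\,e^{\sum_{n=1}^NV(X_n)},\qquad V(x)=\beta^2\sum_{i<j}\one_{x_i=x_j}.
\end{equation}
For a function $F$ on $\cX$, let
\[
\cA F(x)=\DE F(x+\xi)-F(x),\qquad \cH F(x)=\log\DE\, e^{F(x+\xi)-F(x)}.
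\]

\subsection{The one-step estimate}
Call $x\in\cX$ \emph{$(\eps,r)$-sparse} if each closed disc of radius $5r$ centred at a particle contains at most $\eps L$ particles. Let $\cN_r(x)$ be the number of pairs $i<j$ with $|x_i-x_j|\le5r$, and set
\[
g_r=\frac{\beta^2}{1-\hb^2\log (r^2)/L}.
\]
On sparse configurations, the next theorem replaces $V$ by a smooth potential of range $r$ and strength $g_r$.

\begin{theorem}\label{th:step}
Let $U$ be a smooth radial probability density supported in the unit disc. There are $\eps_0,r_{\min},C>0$, depending only on $\hb$ and $U$, with the following property. For $r\in[r_{\min},\sqrt N]$, $\eps\in[1/L,\eps_0]$ and $q\ge2$, there is $\Phi:\cX\to\R$ such that:

{\rm(a)} $\Phi(0)\le\binom q2(\log(g_r/\beta^2)+C\eps)+Cq^3/L$, and $\Phi(x)\ge-Cq^2/L$ for all $(\eps,r)$-sparse $x$.

{\rm(b)} Let $x$ be $(\eps,r)$-sparse, let $F\in C^1(\R^{2q})$, and put $b_i=\nabla_iF(x)\in\R^2$. Assume that, for every $i$, $|b_i|\le B/r$ and $|\nabla_iF-b_i|\le B/r^2$ on $x+[-1,1]^{2q}$. Then, at $x$,
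\begin{equation}\label{eq:step}
\begin{aligned}
V+\cH(\Phi+F)\le{}&\cA F+\Big(\frac12+\eps\Big)\sum_i|b_i|^2+4g_r\sum_{i<j}U_r(x_i-x_j)\\
&+\frac CL\sum_{\substack{i<j\\|x_i-x_j|\le r}}\frac{|b_i-b_j|}{\br{x_i-x_j}}
+C\Big(\eps+\frac1r\Big)\frac{\cN_r}{Lr^2}+C_{B,\eps}\frac q{r^3}.
\end{aligned}
\end{equation}
The constant $C_{B,\eps}$ depends also on $B$ and $\eps$, and it vanishes when $B=0$.
\end{theorem}

\subsection{Proof of Theorem \ref{th:small}}
Take $r=\sqrt N$, $\eps=q/L\le\eps_0$ and $F=0$. Every configuration is sparse, so $V+\cH\Phi\le Cq^2/(LN)$ everywhere. By the Markov property,
\[
\DE_0\,e^{\sum_{n=0}^{N-1}V(X_n)+\Phi(X_N)}\le e^{\Phi(0)+Cq^2/L}.
\]
Since $V(X_N)\le V(0)$ and $\log(g_r/\beta^2)=\lambda^2$, part (a) gives the upper bound.

For the lower bound, expand \eqref{eq:moment} with $q=2$ over $k$ collision times, and keep only gaps of length at most $N/k$. As $R_N-R_{\lfloor N/k\rfloor}\le C\log(2k)$, this gives
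\[
\IE[W_N^2]\ge1+\sum_{k\ge1}(\beta^2R_{\lfloor N/k\rfloor})^k\ge e^{\lambda^2}-C/L .
\]
Now apply \eqref{eq:LX}.\qed

\subsection{The transfer operator at one scale}
For the rest of this section, $q/L\to\alpha\in(0,\alpha_0)$, and $s\in(0,1]$ is fixed with $a(s)<\kappa_*$. Fix $\eta\in(0,1/4)$ so small that
\begin{equation}\label{eq:eta}
2(1+5\eta)a(s)<4\kappa_*(\tfrac12-\eta).
\end{equation}
Constants may now depend on $\alpha,s,\eta$.

Let $T(x,y)=e^{V(x)/2}P(x,y)e^{V(y)/2}$, acting on $\ell^2(\cX)$. To follow the diffusive spreading of the walks, we conjugate $T$ by a weight. Put
\[
\theta(y)=\frac{\br{\eta y}-1}{2\eta^2},\qquad\Theta_n(x)=\sum_i\theta(x_i/\sqrt n),\qquad T_n=e^{-\Theta_n}Te^{\Theta_{n+1}},
\]
and let $\cW=\frac12y\cdot\nabla\theta-\frac12|\nabla\theta|^2$. Since $\nabla\theta=y/(2\br{\eta y})$, we have
\begin{equation}\label{eq:W}
2|\nabla\theta|^2\le y\cdot\nabla\theta\le4\cW .
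\end{equation}
The function $\cW$ is Lipschitz, is at least $|y|^2/(8\br y)$, and tends to $|y|^2/8$ as $\eta\to0$.

Let $k$ be the probability density proportional to $e^{-\br{Kz}}$, and let $U$ be the one proportional to $\chi(2\,\cdot)\,(k*k)$. We take $K=K(\eta)$ so large that $U\le(1+\eta)k*k$. Each derivative of $k$ is bounded by a multiple of $k$. To a configuration $x$ and a scale $r$ we attach
\[
\rho=\frac1q\sum_ik_r(\cdot-x_i),\qquad\sigma=\frac1{r^2\sqrt q},\qquad\varphi=\sqrt{\rho+\sigma}-\sqrt\sigma .
\]
Then $\rho=\varphi^2+2\sqrt\sigma\varphi$, and therefore
\begin{equation}\label{eq:rhophi}
\|\varphi\|_2\le1,\qquad\int\rho^2\le(1+\eta)\int\varphi^4+C\sigma .
\end{equation}
With $I=\int|\nabla\varphi|^2$, define
\[
\cF_r(x)=2(1+5\eta)\,a\Big(\frac{\log r^2}L\Big)\int\varphi^4-\Big(\frac12-\eta\Big)I-\frac{1-\eta}{qn}\sum_i\cW(x_i/\sqrt n).
\]
Finally, put $\bar r_n=\min\{L^{-1/100}\sqrt n,\,N^{s/2}\}$.

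\begin{proposition}\label{prop:scale}
There are $\eps\in(0,\alpha/2)$ and $C$ such that, for $\sqrt L\le n\le N$, $r_{\min}\le r\le\bar r_n$ and any set $\cY$ of $(\eps,r)$-sparse configurations,
\[
\log\|\one_\cY T_n\one_\cY\|\le q\sup_\cY\cF_r+C\Big(\frac q{r^3}+\frac{\sqrt q}{r^2}\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a test function.} Let $\Psi(x)=\frac q2\int j(\rho)$, where $j(0)=0$ and $j'(t)=\log(1+t/\sigma)$. Put $f=\nabla\rho/(2(\rho+\sigma))=\nabla\varphi/\sqrt{\rho+\sigma}$. Integration by parts gives $\nabla_i\Psi=(k_r*f)(x_i)$. Hence
\begin{equation}\label{eq:gradPsi}
|\nabla\Psi|^2\le\sum_i(k_r*|f|^2)(x_i)=q\int\rho|f|^2\le qI .
\end{equation}
Similarly,
\[
\Delta\Psi=\frac q2\int j'(\rho)\Delta\rho+\frac1{2q}\sum_i\int\frac{|\nabla k_r(\cdot-x_i)|^2}{\rho+\sigma}\le-2qI+\frac{C\sqrt q}{r^2}.
\]
Let $\partial_\zeta$ be the derivative in $x$ in a direction $\zeta\in[-1,1]^{2q}$. For $m\le2$ we have $|\partial_\zeta^m\rho|+r|\partial_\zeta^m\nabla\rho|\le Cr^{-m}\rho$, and so
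\begin{equation}\label{eq:reg}
|\partial_\zeta^m\nabla_i\Psi|\le Cr^{-m-1}.
\end{equation}
Since $r\le\sqrt n$, the function $\Theta=(\Theta_n+\Theta_{n+1})/2$ also satisfies \eqref{eq:reg}. Thus Theorem \ref{th:step}(b) applies to $F=\Psi\pm\Theta$ with $B=C$, and $\cA F=\frac12\Delta F+O(q/r^3)$.

\emph{Step 2: row sums.} Let $D=\Theta_n-\Theta_{n+1}$, and set
\[
\mathcal R_\pm=V-D+\cH(\Phi+\Psi\pm\Theta),\qquad J=\tfrac12\Delta\Theta+\nabla\Psi\cdot\nabla\Theta .
\]
We claim that, for small enough $\eps$, on $\cY$,
\begin{equation}\label{eq:rows}
\mathcal R_\pm\le\pm J+q\cF_r+C_\eps(q/r^3+\sqrt q/r^2).
\end{equation}
We go through the terms of \eqref{eq:step}. In this step, constants $C$ do not depend on $\eps$. By Step 1, up to errors allowed in \eqref{eq:rows}, the first two terms add up to at most
\[
\pm J-(\tfrac12-2\eps)qI+(\tfrac12+2\eps)|\nabla\Theta|^2 .
\]
Put $y_i=x_i/\sqrt n$. For $t\in[n,n+1]$, the formula for $\nabla\theta$ gives $-\partial_t\theta(x_i/\sqrt t)\ge\frac n{2t^2}\,y_i\cdot\nabla\theta(y_i)$. Hence $D\ge\sum_iy_i\cdot\nabla\theta(y_i)/(2n+2)$. Also $|\nabla\Theta|^2\le\sum_i|\nabla\theta(y_i)|^2/n$. By \eqref{eq:W},
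\[
-D+(\tfrac12+2\eps)|\nabla\Theta|^2\le-\frac{1-4\eps-2/n}{n}\sum_i\cW(y_i).
\]
Next, $\sum_{i,j}(k*k)_r(x_i-x_j)=q^2\int\rho^2$ and $g_r\ge c/L$, so
\[
4g_r\sum_{i<j}U_r(x_i-x_j)\le2(1+\eta)g_rq^2\int\rho^2,\qquad\frac{\cN_r}{Lr^2}\le Cg_rq^2\int\rho^2 .
\]
Sparseness also gives $\cN_r/(Lr^3)\le q/r^3$.

It remains to bound the term with $b_i-b_j$. If $|x_i-x_j|\le r$, then
\[
|b_i-b_j|\le C|x_i-x_j|\big(r^{-1}(k_r*|f|)(x_i)+n^{-1}\big).
\]
Let $n_i\le\eps L$ be the number of $j\ne i$ with $|x_i-x_j|\le r$. By Young's inequality and \eqref{eq:gradPsi}, the term is at most
\[
\frac\eta2qI+C\sum_i\frac{n_i^2}{L^2r^2}+\frac{C\cN_r}{Ln}
\le\frac\eta2qI+C\Big(\eps+\frac{r^2}n\Big)\frac{\cN_r}{Lr^2}.
\]
Now $r^2/n\to0$ and $qg_r=(1+o(1))\,a(\log (r^2)/L)$, both uniformly. Adding these bounds and using \eqref{eq:rhophi} proves \eqref{eq:rows}. From now on $\eps$ is fixed.

\emph{Step 3: a Schur test.} Let $G_\pm=\Phi+\Psi\pm\Theta$. The kernels
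\[
K_\pm(x,y)=P(x,y)\exp\big(G_\pm(y)-G_\pm(x)-\cH G_\pm(x)\big)
\]
are stochastic, and
\[
T_n(x,y)=e^{(\mathcal R_+(x)+\mathcal R_-(y))/2}\sqrt{K_+(x,y)K_-(y,x)} .
\]
By Cauchy--Schwarz, the square root is the kernel of a contraction of $\ell^2$. By \eqref{eq:reg}, $|J(x)-J(y)|\le Cq/r^3$ for $x\sim y$. The proposition now follows from \eqref{eq:rows}.
\end{proof}

\subsection{The lattice scale}
\begin{lemma}\label{lem:lattice}
For each $c_1>0$ there is $c>0$ such that $\cY=\{V\ge c_1q\}$ satisfies $\|\one_\cY T\one_\cY\|\le e^{-cq}$.
\end{lemma}

\begin{proof}
Let $f,f'\ge0$ be unit vectors with finite support in $\cY$, such that $Z=\langle f,Tf'\rangle>0$. Let $(X,Y)$ have law $f(x)T(x,y)f'(y)/Z$. Then
\[
\log Z=\DE\log[f(X)T(X,Y)f'(Y)]+H(X,Y).
\]
Since $\DE\log f(X)\le-H(X)/2$, and likewise for $f'$,
\[
2\log Z\le\DE[V(X)+V(Y)]-2q\log4+H(Y|X)+H(X|Y).
\]
The right side is concave in the joint law. In bounding it, we may therefore assume that the pairs $(X^i,Y^i)$, $i\le q$, are exchangeable.

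Let $m=\lfloor\sqrt q\rfloor$ and $\mathcal Z=(X^i,Y^i)_{i\le m}$. By the chain rule,
\[
H(Y|X)\le m\log4+(q-m)H(Y^q|X^q,\mathcal Z),
\]
and the same holds with $X$ and $Y$ exchanged. Let $\mu,\nu$ be the laws of $X^q,Y^q$ given $\mathcal Z$. The measure $\mu$ lives on one coset of $2\Z^2$, so \eqref{eq:kappa0} applies to the conditional law of $(X^q,Y^q)$.

Put $p=\DP(X^1=X^2)$ and $p'=\DP(Y^1=Y^2)$. If $\hat\mu$ is the empirical measure of $X^1,\dots,X^m$, then
\[
\DE\|\mu\|_2^2\ge2\DE\langle\mu,\hat\mu\rangle-\DE\|\hat\mu\|_2^2\ge p-1/m,
\]
and similarly for $\nu$. Altogether,
\[
2\log Z\le\beta^2\binom q2(p+p')-(q-m)\frac{\kappa_0}2\Big(p+p'-\frac2m\Big).
\]
Here $q\beta^2\to a(0)<\kappa_0$, and $p,p'$ are bounded below because $X,Y\in\cY$.
\end{proof}

\subsection{Proof of the upper bounds in Theorem \ref{th:main}}\label{sec:upper}
In case (iii) it suffices to note that $V\le CL$. In case (i) we take $s=1$. In case (ii), the solution of $a(s_*)=\kappa_*$ is $s_*=\hb^{-2}-\pi\alpha/\kappa_*$. It lies in $(0,1)$ by \eqref{eq:kappas}, and we take any $s\in(0,s_*)$. Let $\sqrt L\le n\le N$.

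\emph{Step 1: localization.} Let $\ell(x)$ be the least radius of a closed disc that is centred at a particle and contains more than $\eps L$ particles. Then $x$ is $(\eps,r)$-sparse exactly when $\ell(x)>5r$. Also $|\ell(x)-\ell(y)|\le3$ for $x\sim y$.

Let $r_*\ge r_{\min}$ be a large constant. Put $r_j=2^{-j}\bar r_n$ for $0\le j\le m$, where $r_m\in[r_*,2r_*)$, and put $r_{m+1}=r_m$. Define functions $\chi_0,\dots,\chi_{m+1}$ of $\ell$ as follows. On $[5r_j,10r_j]$, $j\le m$, the functions $\chi_j$ and $\chi_{j+1}$ are the sine and cosine of $\frac\pi2\log_2(\ell/5r_j)$. Above $10r_0$ we set $\chi_0=1$, and below $5r_m$ we set $\chi_{m+1}=1$. All other values are zero. We regard the $\chi_j$ as functions on $\cX$, and let $\cY_j=\{\chi_j\ne0\}$.

We have $\sum_j\chi_j^2=1$. If $x\in\cY_j$ and $y\sim x$, then
\[
\sum_l\chi_l(x)\chi_l(y)=1-\frac12\sum_l(\chi_l(x)-\chi_l(y))^2\ge e^{-C/r_j^2}.
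\]
Hence $1\le\sum_je^{C/r_j^2}\chi_j(x)\chi_j(y)$ whenever $x\sim y$. As $T_n$ has a nonnegative kernel, Cauchy--Schwarz gives
\[
\log\|T_n\|\le\max_jM_j,\qquad M_j=\log\|\one_{\cY_j}T_n\one_{\cY_j}\|+C/r_j^2 .
\]

\emph{Step 2: small scales.} Let $1\le j\le m$. Configurations in $\cY_j$ are $(\eps,r_j)$-sparse and have more than $\eps L$ particles in a disc of radius $20r_j$. At scale $r_j$ we therefore have $\int\rho^2\ge c/r_j^2$, and so $\int\varphi^4\ge c/r_j^2$ by \eqref{eq:rhophi}. Since $I\ge4\kappa_*\int\varphi^4$, \eqref{eq:eta} gives $\cF_{r_j}\le-c/r_j^2$, with $c$ independent of $r_*$. Choosing $r_*$ large, Proposition \ref{prop:scale} yields $M_j\le-cq/r_j^2\le-q/n$.

On $\cY_{m+1}$, more than $\eps L$ particles share a bounded number of sites, so $V\ge c_1q$. Entrywise, $T_n\le e^{Cq/\sqrt n}T$. Lemma \ref{lem:lattice} then gives $M_{m+1}\le-q/n$.

\emph{Step 3: the top scale.} Since $\cF_{r_0}\le0$, we have $M_0\le q/\bar r_n^2$. In case (i) we need a finer bound. Define
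\[
\cE_\eta(a)=\sup_{\|\varphi\|_2\le1}\int\Big(2(1+5\eta)a\varphi^4-(\tfrac12-\eta)|\nabla\varphi|^2-\big((1-\eta)\cW-\tfrac12\big)\varphi^2\Big).
\]
On $[0,a(1)]$ this function is nondecreasing, with values in $[0,1/2]$.

Take $r=r_0=L^{-1/100}\sqrt n$, and rescale by $\tilde\varphi(y)=\sqrt n\varphi(\sqrt ny)$ and $\tilde\rho(y)=n\rho(\sqrt ny)$. As $\cW$ is Lipschitz, $q^{-1}\sum_i\cW(x_i/\sqrt n)=\int\cW\tilde\rho+o(1)$. The difference $\tilde\rho-\tilde\varphi^2=2\sqrt{n\sigma}\,\tilde\varphi$ is nonnegative and tends to $0$ in $L^2$. The function $(1-\eta)\cW-\frac12$ is positive outside a bounded set. It follows that
\[
\frac{1-\eta}q\sum_i\cW(x_i/\sqrt n)-\frac12\ge\int\big((1-\eta)\cW-\tfrac12\big)\tilde\varphi^2-o(1).
\]
The errors $q/r_0^3$ and $\sqrt q/r_0^2$ are $o(q/n)$. Together with Step 2 we obtain, uniformly in $n$,
\begin{equation}\label{eq:Tn}
\log\|T_n\|\le\frac qn\Big(\cE_\eta\big(a(\log n/L)\big)-\frac12+o(1)\Big).
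\end{equation}

\emph{Step 4: conclusion.} Let $n_0=\lceil\sqrt L\rceil$. Then $T^{N-n_0}1=e^{\Theta_{n_0}}T_{n_0}\cdots T_{N-1}e^{-\Theta_N}$. Moreover $V\le Cq$, $\Theta_{n_0}(X_{n_0})\le qn_0$ and $\|e^{-\Theta_N}\|_2\le(CN)^{q/2}$. By \eqref{eq:moment},
\[
\log\IE[W_N^q]\le\sum_{n=n_0}^{N-1}\log\|T_n\|+\frac{qL}2+o(L^2).
\]
In case (ii) the right side is at most $\sum_nq/\bar r_n^2+O(L^2)=N^{1-s+o(1)}$, and we let $s\uparrow s_*$. In case (i), \eqref{eq:Tn} gives
\[
\limsup_{N\to\infty} L^{-2}\log\IE[W_N^q]\le\alpha\int_0^1\cE_\eta(a(t))\,dt .
\]
By the reverse Fatou lemma, it remains to show that $\limsup_{\eta\to0}\cE_\eta(a)\le\cE(a)$ for $0\le a<\kappa_*$. By the definition of $\kappa_*$, near-maximizers $\varphi_\eta$ are bounded in $H^1$, and $\int\br y\varphi_\eta^2$ is bounded. Along a subsequence they converge weakly in $H^1$, and strongly in $L^2\cap L^4$, to some $\varphi$ with $\|\varphi\|_2\le1$. By lower semicontinuity, the limit of their values is at most the integral in \eqref{eq:E} evaluated at $\varphi$. This is at most $\|\varphi\|_2^2\,\cE(a)\le\cE(a)$.\qed

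\section{Sparse configurations - Proof of Theorem \ref{th:step}}\label{sec:step}
The function $\Phi$ is a sum over pairs plus a sum over triples. The pair terms cancel $V$. The triple terms absorb the error created by two pairs that share a particle.

\subsection{A truncated Green function}
For $f$ on $2\Z^2$, let $\cL f(z)=\DE f(z+\xi_1-\xi_2)-f(z)$. If $f$ is smooth, $\cL f-\Delta f$ is bounded by a multiple of the fourth derivatives of $f$ near $z$. By \cite[Proposition 4.4.2 and Theorem 4.4.4]{LL}, the potential kernel $\mathfrak a$ of $\cL$ is even and satisfies
\[
\cL\mathfrak a=\one_0,\qquad \mathfrak a(z)=\tfrac2\pi\log|z|+c_0+O(|z|^{-2}).
\]

\begin{lemma}\label{lem:green}
On $2\Z^2$ there are even functions $G,\gamma$, supported in $\{|z|\le2r\}$, and an odd vector field $v$, supported in $\{|z|\le r\}$, with the following properties.
\begin{enumerate}
\item[(a)] $G(0)=\frac2\pi\log r+O(1)$, $-C\le G\le CL$, and $\cL G=-\one_0+4U_r+O(r^{-3})$.
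\item[(b)] $G(z')-G(z)=v(z)\cdot(z'-z)+O(\br z^{-2})$ for $|z'-z|\le3$. Also $|v(z)|\le C\br z^{-1}$, and $|v(z)|^2\ge c|z|^{-2}-Cr^{-2}$ for $z\ne0$.
\item[(c)] $|G(z')-G(z)|+|z||v(z')-v(z)|\le C|z'-z|/|z|$ for $0<|z'-z|\le|z|/2$.
\item[(d)] $|\gamma|\le C$, $|\gamma(z')-\gamma(z)|\le C\br z^{-2}$ for $|z'-z|\le3$, and $\cL\gamma\le\frac12\one_0-c\br z^{-3}+Cr^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=\frac2\pi(U*\log|\cdot|-\log|\cdot|)$. By Newton's theorem, $\Gamma$ is nonnegative and vanishes outside the unit disc. Away from the origin, $\Delta\Gamma=4U$. Put $v(0)=0$ and, for $z\ne0$,
\begin{align*}
G(z)&=\Gamma(z/r)-\chi(z/r)\big(\mathfrak a(z)-\tfrac2\pi\log|z|-c_0\big),\\
v(z)&=\nabla[\Gamma(\cdot/r)](z)=-\frac{2z}{\pi|z|^2}\int_{|y|>|z|/r}U(y)\,dy .
\end{align*}
For $|z|\le r$ the first formula reads
\[
G(z)=\tfrac2\pi(U*\log|\cdot|)(z/r)+\tfrac2\pi\log r+c_0-\mathfrak a(z).
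\]
This defines $G(0)$, and gives the formula for $\cL G$ when $|z|\le r/2$. For $|z|>r/2$ we use the following consequence of $|\nabla\chi|\le C$:
\begin{equation}\label{eq:cut}
f=O(r^{-2})\text{ near }z,\quad\cL f(z)=O(r^{-3})\quad\Longrightarrow\quad\cL(\chi(\cdot/r)f)(z)=O(r^{-3}).
\end{equation}
The other claims in (a)--(c) follow from these formulas and from $G=\Gamma(\cdot/r)+O(|z|^{-2})$.

For (d), note that $\Delta\br z^{-1}\sim|z|^{-3}$ at infinity. So $\cL\br z^{-1}\ge\frac12\br z^{-3}$ outside a finite symmetric set $D\subset2\Z^2$. The function $f(z)=\sum_{y\in D}(\mathfrak a(z)-\mathfrak a(z-y))$ satisfies $\cL f=|D|\one_0-\one_D$, and it is $O(\br z^{-2})$ by the symmetry of $D$. Take $\gamma=c_2\chi(z/r)(C_2f-\br z^{-1})$, with $C_2$ large and then $c_2$ small. For $|z|>r/2$, apply \eqref{eq:cut} to $f$.
\end{proof}

\subsection{The pair term}
Let $\delta=A\eps$, where the large constant $A$ is chosen below. Set
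\[
w(z)=\Big(\frac1{L^2\br z^2}+\frac1{L\br z^3}\Big)\one_{|z|\le3r},\qquad g=\frac{\beta^2}{1-\beta^2G(0)}=g_r(1+O(1/L)).
\]
With $K=12/(1-\hb^2)$ and $\psi(t)=(1-\delta)\log(1+(1+K\delta)t)$, define
\[
h=\psi(gG)+\delta\beta^2\gamma,\qquad u=g\,\psi'(gG)\,v .
\]

\begin{lemma}\label{lem:pair}
If $A$ is large and $\delta$ is small, then, with constants independent of $A$ and $\delta$,
\begin{gather}
\beta^2\one_0+\cL h+|u|^2\le-c\delta w+4g_rU_r+\frac{C(\delta+1/r)}{Lr^2}\one_{|z|\le3r},\label{eq:pair}\\
h(z')-h(z)=u(z)\cdot(z'-z)+O(L^{-1}\br z^{-2})\one_{|z|\le3r}\quad\text{for }|z'-z|\le3,\label{eq:hinc}\\
|u(z)|\le\frac C{L\br z},\qquad|u(z')-u(z)|\le\frac{C|z'-z|}{L|z|^2}\quad\text{for }0<|z'-z|\le\frac{|z|}2.\label{eq:u}
\end{gather}
\end{lemma}

\begin{proof}
The values of $gG$ lie in $[-C/L,C]$. On this interval the first three derivatives of $\psi$ are bounded, so \eqref{eq:hinc} and \eqref{eq:u} follow from Lemma \ref{lem:green}. On the same interval, $0<\psi'\le1+C\delta$ and $\psi''+(\psi')^2\le-c\delta$.

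Let $t_0=gG(0)$, so that $1+t_0=g/\beta^2\le K/6$. If $K\delta\le1$, then
\begin{equation}\label{eq:origin}
g\psi'(t_0)=\frac{g(1-\delta)}{1+t_0-K\delta/(1+K\delta)}\ge\beta^2\frac{1-\delta}{1-3\delta}\ge(1+\delta)\beta^2 .
\end{equation}
By Lemma \ref{lem:green}(b), an increment of $G$ from $z$ has second moment $2|v(z)|^2+O(\br z^{-3})$. Taylor's formula gives
\[
\cL\psi(gG)+|u|^2=g\psi'(gG)\,\cL G+g^2\big(\psi''+(\psi')^2\big)(gG)\,|v|^2+O(L^{-2}\br z^{-3}).
\]
Add $\beta^2\one_0+\delta\beta^2\cL\gamma$ and insert Lemma \ref{lem:green}. By \eqref{eq:origin}, the coefficient of $\one_0$ is at most $-\delta\beta^2/2$. The term with $|v|^2$ supplies the first half of $-c\delta w$ for $z\neq0$, and $\gamma$ supplies the second half. The second half absorbs the Taylor remainder, because $\delta\ge A/L$. This proves \eqref{eq:pair} for $|z|\le3r$. For $|z|>3r$ both sides vanish.
\end{proof}

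\subsection{The triple term}
For a set $\Delta$ of three indices, let $s_\Delta=\sum_{i\in\Delta}|x_i-\bar x_\Delta|^2$, where $\bar x_\Delta$ is the centre of mass. Call $\Delta$ \emph{active} if $s_\Delta\le9r^2$. The particles of an active triple are within $5r$ of each other. So, in a sparse configuration, each index lies in at most $(\eps L)^2$ active triples, and there are at most $\eps L\cN_r$ active triples in all.

The quantity $s_\Delta$ is the squared norm of an orthogonal projection of $x$ of rank four. Hence the Laplacian of $\log(K'+s_\Delta)$ is at least $4/(K'+s_\Delta)$, while its fourth derivatives are $O((K'+s_\Delta)^{-2})$. Fix $K'$ so large that $\cA\log(K'+s_\Delta)\ge1/(K'+s_\Delta)$. Regarding $\chi$ as a function of the radius, put
\[
t_\Delta=\chi(\sqrt{s_\Delta}/r)\log\frac{r^2}{K'+s_\Delta}.
\]
Then $-C\le t_\Delta\le L$. If $\Delta$ is not active, $t_\Delta$ vanishes at $x$ and at all $y\sim x$. If it is active, then
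\begin{equation}\label{eq:triple}
\cA t_\Delta\le-\frac c{1+s_\Delta}+\frac C{r^2},\qquad|t_\Delta(y)-t_\Delta(x)|\le\frac C{\sqrt{1+s_\Delta}}\quad\text{for }y\sim x.
\end{equation}

\subsection{Proof of Theorem \ref{th:step}}
With a constant $A'\ge1$ to be chosen, define
\[
\Phi(x)=\sum_{i<j}h(x_i-x_j)+\frac{A'}{L^2}\sum_\Delta t_\Delta(x).
\]
Part (a) follows from $h(0)=\log(g_r/\beta^2)+O(\delta)$, $h\ge-C/L$, and the bounds on $t_\Delta$.

We turn to (b). Until $A$ and $A'$ are fixed, the constants $c,C$ do not depend on them. Let
\[
\cS_2=\sum_{i<j}w(x_i-x_j),\qquad\cS_3=\frac1{L^2}\sum_{\Delta\text{ active}}\frac1{1+s_\Delta}.
\]
Write $u_{ij}=u(x_i-x_j)=-u_{ji}$ and $u_i=\sum_{j\ne i}u_{ij}$. Put $p_{ij}=\br{x_i-x_j}^{-1}\one_{|x_i-x_j|\le3r}$, and
\[
e_i'=\frac1L\sum_{j\ne i}p_{ij}^2,\qquad e_i''=\frac1{L^2}\sum_{\Delta\ni i\text{ active}}\frac1{\sqrt{1+s_\Delta}},\qquad e_i=C\Big(e_i'+A'e_i''+\frac B{r^2}\Big).
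\]
Switch one coordinate of $\xi_i$ from $-1$ to $1$. By \eqref{eq:hinc} and \eqref{eq:triple}, $(\Phi+F)(x+\xi)$ changes by twice the corresponding coordinate of $b_i+u_i$, up to an error of at most $e_i$.

The bounded differences inequality states that $\log\DE e^f\le\DE f+\frac12\sum_mc_m^2$ if changing the $m$th independent variable changes $f$ by at most $2c_m$. It gives
\begin{equation}\label{eq:McD}
\cH(\Phi+F)\le\cA\Phi+\cA F+\sum_i\Big(\frac{|b_i|^2}2+b_i\cdot u_i+\frac{|u_i|^2}2+(|b_i|+|u_i|+e_i)e_i\Big).
\end{equation}

\emph{The mixed term.} We have $\sum_ib_i\cdot u_i=\sum_{i<j}(b_i-b_j)\cdot u_{ij}$. By \eqref{eq:u}, this is bounded by the fourth term on the right of \eqref{eq:step}.

\emph{The square.} Expanding,
\[
\frac12\sum_i|u_i|^2=\sum_{i<j}|u_{ij}|^2+\sum_{\Delta=\{i,j,l\}}\big(u_{ij}\cdot(u_{il}-u_{jl})+u_{il}\cdot u_{jl}\big).
\]
The last summand is symmetric in $i,j,l$. It vanishes if $\Delta$ is not active or if the three points coincide. Otherwise, label the points so that $ij$ is the shortest side and $il$ is the longest, of length $\ell\ge2$. Then $|x_j-x_l|\ge\ell/2$. If $|x_i-x_j|>\ell/2$, the summand is $O(L^{-2}\ell^{-2})$ by the first bound in \eqref{eq:u}. If $|x_i-x_j|\le\ell/2$, the same holds by using both bounds in \eqref{eq:u}. Hence
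\begin{equation}\label{eq:square}
\frac12\sum_i|u_i|^2\le\sum_{i<j}|u_{ij}|^2+C\cS_3\le C(\cS_2+\cS_3).
\end{equation}

\emph{The errors.} For each $i$, at most $\eps L$ of the $p_{ij}$ are nonzero, and all are at most $1$. By H\"older's inequality,
\[
\sum_i(|u_i|+e_i')e_i'\le\frac C{L^2}\sum_i\Big(\sum_{j\ne i}p_{ij}\Big)\Big(\sum_{j\ne i}p_{ij}^2\Big)\le\frac{C\eps}L\sum_{i\ne j}p_{ij}^3\le C\eps\cS_2 .
\]
From $(B/r)p_{ij}^2\le\eps p_{ij}^3+\eps^{-2}(B/r)^3$ we get $\sum_i|b_i|e_i'\le2\eps\cS_2+C_{B,\eps}q/r^3$. By Cauchy--Schwarz and the count of active triples, $\sum_i(e_i'')^2\le3\eps^2\cS_3$. Clearly $\sum_i|b_i|B/r^2\le B^2q/r^3$. To the products $|b_i|e_i''$, $|u_i|e_i''$ and $|u_i|B/r^2$ we apply Young's inequality, with weight $\eps$ on the first factor, and then \eqref{eq:square}. In total,
\[
\sum_i(|b_i|+|u_i|+e_i)e_i\le\eps\sum_i|b_i|^2+C\eps\cS_2+CA'^2\eps\cS_3+C_{B,\eps}\frac q{r^3}.
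\]

\emph{Conclusion.} Insert these bounds in \eqref{eq:McD}, add $V$, and use \eqref{eq:pair} and \eqref{eq:triple}. We obtain \eqref{eq:step}, with constants that depend on $A$ and $A'$, and with the additional terms
\[
(C-cA)\eps\,\cS_2+(C-cA'+CA'^2\eps)\,\cS_3
\]
on the right. Both are nonpositive if we choose $A$ and $A'$ large and then $\eps_0$ small. The last choice also makes $\delta$ small enough for Lemma \ref{lem:pair}.\qed

\section{Lower bounds}\label{sec:lower}
We change the law of each walk independently and apply Jensen's inequality. Throughout, $q/L\to\alpha$.

\subsection{Collisions in a short window}
Tilting a step by $b\in\R^2$ means weighting it proportionally to $e^{b\cdot\xi}$. This costs relative entropy at most $|b|^2/2$. A tilt that is constant over a time interval does not change the bridges over that interval. We will use that, by \cite[Proposition 3.4]{CZ1}, for every $\hb<1$,
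\begin{equation}\label{eq:second}
\DE_0^{\otimes2}e^{\beta^2\sum_{t=1}^n\one_{S_t^1=S_t^2}}=\frac{1+o(1)}{1-\hb^2\log n/L}\qquad(n\to\infty,\ n\le N).
\end{equation}

\begin{lemma}\label{lem:window}
Let $N^c\le R^2\le N$ and $\tau=\lfloor R^2/L^{10}\rfloor$. Let $\mu$ be a probability on a coset of $2\Z^2$ that gives mass at most $CL^{-5}$ to each disc of radius $\sqrt\tau$. Start $q$ independent walks from $\mu$, and tilt a walk started at $z$ by $b(z)$, where $|b|\le C/R$. Put
\[
Z=\DE\big[e^{\sum_{n=1}^\tau V(X_n)}\,\big|\,X_0,X_\tau\big].
\]
For each nonnegative $f\in C_c^\infty(\R^2)$, uniformly in $R,\mu,b$, the mean of $\log Z$ is at least
\[
\frac{2q^2g_R\tau}{R^2}\Big(2\int f(z/R)\,\mu(dz)-\int f^2-o(1)\Big).
\]
\end{lemma}

\begin{proof}
Fix a large $K$ and let $m=\lfloor\tau/K\rfloor$. Let $\mathcal I_{ij}(n,n']$ count the collisions of walks $i$ and $j$ during $(n,n']$. Let $O_{ij}$ be the event that both walks stay within $2K\sqrt\tau$ of their starting points up to time $\tau$. Put
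\[
w_{ij}=\beta^2\sum_{n=m}^{\tau-2m}\DE\Big[\one_{X_n^i=X_n^j}\,e^{\beta^2\mathcal I_{ij}(n,n+m]}\,\one_{O_{ij}}\,\Big|\,X_0,X_\tau\Big].
\]
The identity $e^{\beta^2\mathcal I_{ij}(0,\tau]}=1+(e^{\beta^2}-1)\sum_{n=1}^{\tau}\one_{X_n^i=X_n^j}e^{\beta^2\mathcal I_{ij}(n,\tau]}$ shows that $Z\ge1+\max_{i<j}w_{ij}$.

If $w_{ij}\ne0$, both displacements are at most $2K\sqrt\tau$. By the local limit theorem, the two bridges up to time $\tau-m$ then have density at most $C_K$ with respect to free walks. With \eqref{eq:second}, this gives $w_{ij}\le C_K/L$.

Also, $w_{ij}\ne0$ forces $|X_0^i-X_0^j|\le4K\sqrt\tau$. Given walks $i$ and $j$, the probability that some other pair starts this close is at most $C_Kq^2L^{-5}=o(1)$. So the mean of $\log Z$ is at least $(1-o(1))\binom q2$ times the mean of $w_{12}$. Where $w_{12}\neq0$, the density of the tilt of walks $1$ and $2$ is $1+o(1)$. We may therefore compute the mean of $w_{12}$ without the tilt.

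Let $\mu_n$ be the law of $X_n^1$, restricted to paths that stay within $K\sqrt\tau$ of their start up to time $n$. Apply the Markov property at time $n$, and require both walks to stay within $K\sqrt\tau$ of the collision point afterwards. By H\"older's inequality and \eqref{eq:second} for a slightly larger $\hb$, this requirement lowers the expectation in \eqref{eq:second} by at most $\delta_K$. Here $\delta_K$ denotes quantities that tend to $0$ as $K\to\infty$. Thus
\[
\DE w_{12}\ge(1-\delta_K-o(1))\,g_R\sum_{n=m}^{\tau-2m}\|\mu_n\|_2^2 .
\]
Finally, use $\|\mu_n\|_2^2\ge2\langle\mu_n,\tilde f\rangle-\|\tilde f\|_2^2$, where $\tilde f=4R^{-2}f(\cdot/R)$ on the coset carrying $\mu_n$. This gives
\[
\|\mu_n\|_2^2\ge\frac4{R^2}\Big(2\int f(z/R)\,\mu(dz)-\int f^2-\delta_K-o(1)\Big).
\]
Let $N\to\infty$ and then $K\to\infty$.
\end{proof}

\subsection{Proof of the lower bounds in Theorem \ref{th:main}}
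\emph{Case (i).} Fix an integer $M$. For $1\le l<M$, choose $\varphi_l=e^{\psi_l-|y|^2/4}$ with $\|\varphi_l\|_2=1$ and $\nabla\psi_l\in C_c^\infty$, which attains $\cE(a(l/M))$ up to $1/M$. To find one, add a small multiple of $e^{-|y|^2/4}$ to a nonnegative near-maximizer in $C_c^\infty$, and normalize. Integration by parts gives
\begin{equation}\label{eq:ibp}
\frac12\int|\nabla\psi_l|^2\varphi_l^2=\int\Big(\frac{|\nabla\varphi_l|^2}2+\Big(\frac{|y|^2}8-\frac12\Big)\varphi_l^2\Big).
\end{equation}

Let $t_0=\lceil N^{1/M}\rceil$, and define $\varrho_k=\sqrt{t_k}$, $\tau_k=\lfloor\varrho_k^2/L^{10}\rfloor$ and $t_{k+1}=t_k+\tau_k$, as long as $t_{k+1}\le N$. Put $h_k=\tau_k/\varrho_k^2$ and $Y_k=S_{t_k}/\varrho_k$. Block $l$ consists of the $k$ with $N^{l/M}\le t_k<N^{(l+1)/M}$. Over each block, $\sum h_k\sim L/M$.

Let $Q$ be the law of a walk that is tilted by $\nabla\psi_l(Y_k)/\varrho_k$ during $(t_k,t_{k+1}]$ for $k$ in block $l$, and is untilted at all other times. Let $Z_k$ be the quantity $Z$ for the $k$th window. Condition on all the $X_{t_k}$ in \eqref{eq:moment} and apply Jensen's inequality. This gives
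\begin{equation}\label{eq:jensen}
\log\IE[W_N^q]\ge\sum_l\sum_{k\in\text{block }l}\Big(\DE_{Q^{\otimes q}}\log Z_k-\frac{qh_k}2\DE_Q|\nabla\psi_l(Y_k)|^2\Big).
\end{equation}

We check that Lemma \ref{lem:window} applies with $R=\varrho_k$. Choose a time $t'$ with $t_k-t'\in[\varrho_k^2/4,\varrho_k^2/2]$ that is either a window endpoint or at most $t_0$. Given the past at $t'$, the density of $Q$ on $(t',t_k]$ has bounded second moment, since the tilts are $O(1/\varrho_k)$. By Cauchy--Schwarz, $S_{t_k}$ lies in a given disc of radius $\sqrt{\tau_k}$ with $Q$-probability at most $C\sqrt{h_k}\le CL^{-5}$.

Let $\bar\mu_l$ be the average of the laws of $Y_k$ over block $l$, with weights proportional to $h_k$. We claim that $\bar\mu_l$ converges weakly to $\varphi_l^2\,dy$. The drift at time $t$ is $O(t^{-1/2})$, so all moments of $Y_k$ are bounded and $\bar\mu_l$ is tight. For $f\in C_c^\infty$, Taylor's formula gives
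\[
\DE_Qf(Y_{k+1})-\DE_Qf(Y_k)=h_k\big(\DE_Q\mathcal Gf(Y_k)+o(1)\big),\qquad\mathcal G=\tfrac12\Delta+\nabla\log\varphi_l\cdot\nabla .
\]
Summing over the block shows that every limit point $\bar\mu$ satisfies $\int\mathcal Gf\,d\bar\mu=0$ for all such $f$. By Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}, a probability with this property is stationary for the diffusion generated by $\mathcal G$. This diffusion is nondegenerate with Lipschitz drift, and its only stationary law is $\varphi_l^2\,dy$. The claim follows.

In block $l$ we have $qg_{\varrho_k}\ge a(l/M)-o(1)$. Apply Lemma \ref{lem:window} with $f$ approximating $\varphi_l^2$ in $L^2$. The contribution of the block to \eqref{eq:jensen} is then at least
\begin{equation}\label{eq:block}
q\Big(\sum_kh_k\Big)\Big(2a(l/M)\int\varphi_l^4-\frac12\int|\nabla\psi_l|^2\varphi_l^2-o(1)\Big).
\end{equation}
Use \eqref{eq:ibp}, sum over $l$, and let $M\to\infty$. We obtain $\liminf L^{-2}\log\IE[W_N^q]\ge\Lambda(\alpha)$.

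\emph{Case (ii).} Fix $s\in(s_*,1)$, so that $a(s)>\kappa_*$. There is a normalized $\varphi=e^\psi$ with $2a(s)\int\varphi^4>\frac12\int|\nabla\varphi|^2$, such that $\psi$ is smooth and $\psi+|y|$ is constant outside a compact set. Repeat the construction with $\varrho_k=N^{s/2}$ for all $k$, with $t_0=\lceil N^s\rceil$, and with a single block. Then $\sum h_k\sim N^{1-s}$, and the generator is $\frac12\Delta+\nabla\log\varphi\cdot\nabla$.

Only the proof of tightness changes. It now follows by summing
\[
\DE_Q|Y_{k+1}|^2-\DE_Q|Y_k|^2\le h_k(C-\DE_Q|Y_k|)
\]
over $k$. The analogue of \eqref{eq:block} gives $\log\IE[W_N^q]\ge cqN^{1-s}$. Let $s\downarrow s_*$.

\emph{Case (iii).} Since $a(0)>\kappa_0$, we can choose $(X,Y)$ in \eqref{eq:kappa0} with $2d(X,Y)<a(0)(\|\mu\|_2^2+\|\nu\|_2^2)$. Under $Q$, steer the walk to the law $\mu$ in a bounded number of steps. After that, let it move alternately by the law of $Y$ given $X$ and the law of $X$ given $Y$. Its marginals alternate between $\mu$ and $\nu$, and each pair of steps costs relative entropy $d(X,Y)$. By Jensen's inequality,
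\[
\log\IE[W_N^q]\ge\frac N2\Big(\beta^2\binom q2(\|\mu\|_2^2+\|\nu\|_2^2)-q\,d(X,Y)\Big)-Cq\ge cNL .
\]
This completes the proof of Theorem \ref{th:main}.\qed

\subsection{Proof of Corollary \ref{cor}}
Theorem \ref{th:small} gives \eqref{eq:lognormal} when $q=o(L)$. For the converse, take $\varphi^2$ in \eqref{eq:E} to be the standard Gaussian density. This gives the value $a/(2\pi)$. For $a>0$ this $\varphi$ does not solve the Euler--Lagrange equation, so $\cE(a)>a/(2\pi)$. Hence $\Lambda(\alpha)>\lambda^2\alpha^2/2$ on $(0,\alpha_c)$. By Theorem \ref{th:main}(i) and \eqref{eq:LX}, \eqref{eq:lognormal} fails along any subsequence on which $q/L$ is bounded below. This proves (a).

By the monotonicity of $L^q$ norms, the leading-order asymptotics of both theorems extend to real $q\to\infty$. A change of variables gives
\[
\Lambda(\alpha)=\pi\alpha^2\int_{a(0)}^{a(1)}\cE(t)\,t^{-2}\,dt,
\]
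so $\Lambda$ is $C^1$ on $(0,\alpha_c)$. It is strictly convex, because $\Lambda(\alpha)/\alpha$ is convex and strictly increasing. Parts (b) and (c) now follow by the G\"artner--Ellis argument, with speeds $x_N^2$ and $L^2$ respectively. For upper tails, that argument needs the limiting logarithmic moment generating function only near the relevant positive tilt.\qed

\section{Discussion and concluding remarks}\label{sec:disc}
\begin{enumerate}
\item We have not decided whether $\kappa_0=\kappa_*$. Equality would give $\alpha_c=(1-\hb^2)\kappa_*/(\pi\hb^2)$ for all $\hb<1$. We have proved this formula only for $\hb^2\ge1-1/\pi$. Theorem \ref{th:main} holds in either case.
\item The values $\alpha=\alpha_c$ and $\alpha=\alpha_0$ are not covered. Since $\cE\le1/2$, the limit $\Lambda(\alpha)$ stays bounded as $\alpha\uparrow\alpha_c$, so the change of growth rate at $\alpha_c$ is abrupt.
\item The proof of Theorem \ref{th:main} uses the Gaussian law only through \eqref{eq:moment}. For other environments, sites carrying of order $\log N$ walks are sensitive to the tails of $\omega$, and the thresholds may be different.
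\end{enumerate}

\appendix
\section{Proof of \eqref{eq:kappas}}\label{app}
A Gaussian $\varphi$ in \eqref{eq:E} gives $\kappa_*\le\pi/2$.

For the lower bound on $\kappa_0$, we work in the original coordinates. Let $p(x,y)$ be the joint law of $(X,Y)$, and put $u=\sqrt{\mu+\nu}$, so that $\|u\|_2^2=2$. Summing over edges with $x$ even, and using $\log t\ge1-1/t$,
\[
d(X,Y)=2\sum p(x,y)\log\frac{4p(x,y)}{u(x)u(y)}\ge2-\frac12\sum u(x)u(y)=\frac14\|\nabla u\|_2^2 .
\]
On each row or column, the maximum of $u^2$ is at most half its total variation there. Therefore
\[
\|\mu\|_2^2+\|\nu\|_2^2=\sum u^4\le\tfrac14\|\nabla_1u^2\|_1\|\nabla_2u^2\|_1\le\|u\|_2^2\|\nabla_1u\|_2\|\nabla_2u\|_2\le\|\nabla u\|_2^2 .
\]
Hence $\kappa_0\ge1/2$.

For the upper bound, we use the coordinates of Section \ref{sec:2}. Let $\varphi\in C_c^\infty$ be nonnegative with $\|\varphi\|_2=1$. Take $p(x,y)$ proportional to $\varphi((x+y)/2R)^2$, for $x\in2\Z^2$ and $y-x\in\{\pm1\}^2$. As $R\to\infty$, both $\|\mu\|_2^2$ and $\|\nu\|_2^2$ are asymptotic to $4R^{-2}\int\varphi^4$.

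Where $\varphi(x/R)>0$, the law of $Y-X$ given $X=x$ has relative entropy $R^{-2}(|\nabla\varphi|^2/(2\varphi^2)+o(1))$ with respect to the uniform law. At every $x$, this relative entropy multiplied by $\mu(x)$ is at most
\[
C\max_{y,y'}\big|\sqrt{p(x,y)}-\sqrt{p(x,y')}\big|^2=O(R^{-4}),
\]
and it is $o(R^{-4})$ where $\varphi$ vanishes. The same holds with $X$ and $Y$ exchanged. By dominated convergence, $R^2d(X,Y)\to\int|\nabla\varphi|^2$. Such $\varphi$ suffice for the infimum defining $\kappa_*$, so $\kappa_0\le\kappa_*$.\qed
\end{document}
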